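\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\bW}{\mathbf W}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bd}{\mathbf d}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\D}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Stability of multisolitons]{Asymptotic Stability of Multisolitons for the Focusing Energy Critical Wave Equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that sums of $N\ge2$ ground states moving apart are asymptotically stable for the focusing energy critical wave equation in $\R^3$, on a Lipschitz manifold of codimension $N$. No symmetry is assumed. The solitons have the same sign, their velocities satisfy an explicit open condition, and the perturbation decays at infinity. Because of the $1/|x|$ tails and the zero resonance, the scales do not converge. They obey a delay equation and grow like $t^{2\nu}$, where $\nu$ is determined by the relative velocities. The strong interactions are controlled by reversed estimates along the world lines of the solitons.
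\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the focusing energy critical wave equation
\begin{equation}\label{NLW}
\Box u:=\partial_{tt}u-\Delta u=u^5,\qquad x\in\R^3,
\end{equation}
with $u[t]:=(u(t),\partial_tu(t))\in\HH:=\dot H^1\times L^2$. Its ground state is $W(x)=(1+|x|^2/3)^{-1/2}$. By a soliton we mean the image of $W$ under a dilation, a translation and a Lorentz transformation.

Duyckaerts, Jia, Kenig and Merle \cite{DJKM} proved that bounded solutions split into travelling waves and radiation along a sequence of times. This raises the question of which configurations of solitons persist under perturbation. For one soliton, Krieger and Schlag \cite{KS} constructed a stable manifold of radial data, and Beceanu \cite{Be} treated a wider class of symmetric data. Krieger, Nakanishi and Schlag \cite{KNS} constructed the center-stable manifold in the energy space. In $\R^5$, Martel and Merle constructed multisolitons, proved inelasticity of collisions, and recently obtained a classification \cite{MM1,MM2,MM3}. In $\R^3$, where the tails are much longer, Kadar \cite{Kad} constructed multisolitons without outgoing radiation. These constructions of multisolitons start from $t=\infty$, and they do not describe the evolution of nearby data.

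Asymptotic stability of multisolitons is known in two neighbouring settings. Chen and Jendrej \cite{CJ} proved it, in finite codimension, for Klein--Gordon equations, whose solitons decay exponentially. Chen \cite{C1} proved it for the defocusing quintic equation with moving potentials. There the solitons decay like $1/|x|$, but their positions and sizes are prescribed, and the linearized operators have no zero modes. To our knowledge, no such result was known for the focusing energy critical equation in any dimension. We prove one for \eqref{NLW}.

To state it, let $|v|<1$ and $\gamma_v=(1-|v|^2)^{-1/2}$. Let $B_v$ be the matrix which multiplies the component along $v$ by $\gamma_v$ and fixes $v^\perp$. For $p=(\lambda,y,v)$ with $\lambda>0$ and $y\in\R^3$, set
\[
W_p(x)=\lambda^{-\frac12}W\big(B_v(x-y)/\lambda\big),\qquad \bW_p=(W_p,-v\cdot\nabla W_p).
\]
The soliton with data $\bW_p$ at time $t_0$ is $\lambda^{-1/2}W(z)$, in terms of its \emph{rest coordinates}
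\begin{equation}\label{rest}
z=\frac{B_v(x-y-(t-t_0)v)}{\lambda},\qquad s=\frac{t-t_0}{\gamma_v\lambda}-v\cdot z .
\end{equation}
The operator $-\Delta-5W^4$ has one negative eigenvalue $-\mu^2$, with $L^2$-normalized eigenfunction $Y$. We denote by $\bY_p^\pm$ the Cauchy data at $t=t_0$ of $\lambda^{-1/2}e^{\pm\mu s}Y(z)$.

Given distinct velocities $\mathbf v=(v_1,\dots,v_N)$, $N\ge2$, define the relative rapidities $\theta_{jk}>0$ by $\cosh\theta_{jk}=\gamma_{v_j}\gamma_{v_k}(1-v_j\cdot v_k)$. There is a unique $\nu=\nu(\mathbf v)>0$ for which the system
\begin{equation}\label{nu}
\nu\,\xi_j=\sum_{k\ne j}\frac{e^{-\nu\theta_{jk}}}{\sinh\theta_{jk}}\,\xi_k,\qquad 1\le j\le N,
\end{equation}
has a solution with positive entries. Indeed, the Perron eigenvalue of the matrix on the right is positive and decreasing in $\nu$. We normalize $|\xi|=1$. Both $\nu$ and $\xi$ depend continuously on $\mathbf v$.

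Our initial time is $t=1$. Let $X$ be the space of $\bff\in\HH$ such that the free wave $\phi_{\bff}$ with $\phi_{\bff}[1]=\bff$ is continuous for $t\geq 1$ and
\[
\|\bff\|_X:=\|\bff\|_{\HH}+\sup_{t\ge1,\ x\in\R^3}(t+|x|)\,|\phi_{\bff}(t,x)|<\infty .
\]
By Kirchhoff's formula, $X$ contains every $(f,g)\in C^1\times C^0$ with $|f|\lesssim\jb x^{-2}$ and $|\nabla f|+|g|\lesssim\jb x^{-3}$.

Fix $N\geq 2$, numbers $\lambda_j^0>0$, distinct velocities $|v_j^0|<1$, and points $y_j^0$ such that the $N$ points $y_j^0+(t-1)v_j^0$ are distinct for each $t\ge1$. Assume that
\begin{equation}\label{cond}
\nu(\mathbf v^0)<\tfrac12 .
\end{equation}
For small $\eps>0$, put $p_j^0=(\eps\lambda_j^0,y_j^0,v_j^0)$ and consider the data
\begin{equation}\label{data}
u[1]=\sum_{j=1}^N\bW_{p_j^0}+\bff+\sum_{j=1}^Nb_j\bY^+_{p_j^0}.
\end{equation}
After rescaling, these are solitons of size one at mutual distances of order $1/\eps$.

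\begin{thm}[Asymptotic stability]\label{thm1}
There are $\delta,\eps_0,\kappa,C>0$ with the following property. Let $0<\eps\le\eps_0$ and $\|\bff\|_X\le\delta\sqrt\eps$. Then there is $b=b(\bff)\in\R^N$, $|b|\le C\eps$, such that the solution of \eqref{NLW}, \eqref{data} exists for all $t\ge1$. Moreover, there are $C^1$ parameters $p_j(t)=(\lambda_j,y_j,v_j)(t)$ with $p_j(1)=p_j^0$, velocities $v_j^\infty$, and a free wave $u_L$ with $\|u_L[1]\|_\HH\le\eps^\kappa$, such that for $t\geq 1$
\begin{equation}\label{scat}
\Big\|u[t]-\sum_j\bW_{p_j(t)}-u_L[t]\Big\|_\HH+\sum_j\big(|v_j(t)-v_j^\infty|+|\dot y_j(t)-v_j^\infty|\big)\le(\eps/t)^\kappa .
\end{equation}
With $\nu,\xi$ computed from $\mathbf v^\infty$, and for some $A\in[C^{-1},C]$ independent of $j$,
\begin{equation}\label{law}
\lambda_j(t)=(A+o(1))\,\eps\,\xi_j^2\,\big(t/\gamma_{v_j^\infty}\big)^{2\nu},\qquad t\to\infty .
\end{equation}
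\end{thm}

The $N$ conditions $b=b(\bff)$ are also necessary. Put $\bar v=\frac12(1+\max_j|v_j^0|)$, and let $\mathcal S$ be the set of all sums $\sum_{j=1}^N\bW_{p_j}$ with $|v_j|\le\bar v$.

\begin{thm}[The stable manifold]\label{thm2}
After decreasing $\eps_0$ and increasing $C$, the following holds for some $\eta_*>0$ independent of $\eps$. For $\bff,\bff'$ as in Theorem \ref{thm1},
\[
|b(\bff)-b(\bff')|\le C\|\bff-\bff'\|_\HH .
\]
If $|b|\le\eta_*$ and $b\ne b(\bff)$, then the solution of \eqref{NLW}, \eqref{data} satisfies $\operatorname{dist}_\HH(u[t],\mathcal S)\ge\eta_*$ at some time $t\ge1$ in its interval of existence.
\end{thm}

Letting $\bff$ range over a closed complement of the span of the $\bY^+_{p_j^0}$ in $X$, we obtain a Lipschitz manifold of codimension exactly $N$.

\begin{rem}
Condition \eqref{cond} holds if $\sum_{k\ne j}e^{-\theta_{jk}/2}/\sinh\theta_{jk}<\frac12$ for all $j$. It therefore defines a nonempty open set for every $N$. For $N=2$ it reads $e^{\theta/2}\sinh\theta>2$, which holds when $v_2^0=-v_1^0$ and $|v_1^0|\ge\frac12$. In view of \eqref{law}, it says that the solitons widen more slowly than they separate. We make no claim when $\nu\ge\frac12$, for solitons of different signs, or for perturbations which merely have finite energy. Slowly decaying radiation can change the scale of even a single soliton by a power of $t$; see Donninger--Krieger \cite{DK}.
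\end{rem}

Let us explain the role of the strong interactions. If $u=\sum W_j+h$ with $W_j=W_{p_j(t)}$, the equation for $h$ contains the sources $5W_j^4W_k$, which do not belong to $L^1_tL^2_x$. We treat them by the main idea of Chen \cite{C1,C2}, which builds on the reversed Strichartz estimates of Beceanu and Goldberg \cite{BG}. One takes the time norm first, in a frame moving with the soliton. The wave propagator then acts like a Newton potential, and spatial decay replaces integrability in time. We use this in a weighted $L^\infty_t$ form along curved world lines.

Here the interactions also act on the zero resonance, and this changes the dynamics at leading order. The following computation is heuristic. Put $c_j=\lambda_j^{1/2}$, and let $\tau$ and $r$ be the time and the radius in the rest frame of the $j$-th soliton. Outside its core this soliton emits the wave $\sqrt3\,c_j(\tau-r)/r$, whose regular part at $r=0$ is $-\sqrt3\,c_j'(\tau)$. The resonance forces this part to cancel the field of the other solitons. For straight world lines issuing from one point, this gives
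\begin{equation}\label{panto}
\tau\,c_j'(\tau)=\sum_{k\ne j}\frac{c_k(e^{-\theta_{jk}}\tau)}{\sinh\theta_{jk}} .
\end{equation}
The dominant solution is $c_j=\xi_j\tau^\nu$. The first order response of the scale to an incident wave already appears in \cite{KS,Be}. Scales driven by mutual interaction, without delay, occur in Jendrej--Martel \cite{JM}.

Since the scales are unbounded, we cannot linearize around a fixed charge transfer Hamiltonian as in \cite{C1}. We compare $u$ with one exact soliton at a time, on windows that are long relative to its scale and short relative to $t$. The reversed estimates control everything emitted outside the window. The unstable modes are handled by the topological argument of C\^ote--Martel--Merle \cite{CMM}, and Theorem \ref{thm2} by the classical invariant cone argument, as in \cite{NS}.

\subsection*{Notation}
We write $\jb x=(1+|x|^2)^{1/2}$ and $\mathcal A(f,g)=(g,\Delta f)$. The free group $U(t)=e^{t\mathcal A}$ is unitary on $\HH$. The retarded solution operator
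\[
\G F(t,x)=\int_{\R^3}\frac{F(t-|x-x'|,x')}{4\pi|x-x'|}\,dx'
\]
is Lorentz invariant. In rest coordinates we multiply solutions by $\lambda^{1/2}$ and sources by $\lambda^{5/2}$. Working \emph{in unit scale} means making the same dilation and translation without the boost.

\subsection*{Organization}
Section \ref{sec2} collects facts about $W$. Section \ref{sec3} contains the proofs of both theorems. The two results on the linearized equation which they use are proved in the Appendix.

\section{Preliminaries: The Ground State}\label{sec2}

Set $V=5W^4$, $H=-\Delta-V$ and $Z=\partial_\lambda(\lambda^{-1/2}W(\cdot/\lambda))|_{\lambda=1}$. Since $-\Delta W=W^5$ and $W\sim\sqrt3/|x|$,
\begin{equation}\label{ints}
\int W_p^5=4\pi\sqrt3\,\lambda^{1/2}/\gamma_v,\qquad \int VZ=2\pi\sqrt3 .
\end{equation}
By Lorentz invariance, every soliton $S$ satisfies $S=\G(S^5)$. We recall the following standard facts; see \cite{BE,KS}.

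\begin{lem}\label{spec}
The solutions of $Hf=0$ in $\dot H^1$ are the linear combinations of $Z,\partial_1W,\partial_2W,\partial_3W$. The only negative eigenvalue of $H$ is $-\mu^2$, and it is simple. The function $Y$ and its derivatives are $O(e^{-\mu|x|})$.
\end{lem}

Let $\D=(\lambda\partial_\lambda,\lambda\partial_y,\partial_v)$. The seven vectors $\D\bW_p$ are linearly independent. Along any $C^1$ path $p(t)$,
\begin{equation}\label{path}
\partial_t\bW_p=\mathcal A\bW_p+(0,W_p^5)+\lambda^{-1}m\cdot\D\bW_p,\qquad m:=(\dot\lambda,\dot y-v,\lambda\dot v).
\end{equation}
In rest coordinates, the space
\[
\mathcal K=\operatorname{span}\{Z,\ \partial_iW,\ s\,\partial_iW,\ e^{\mu s}Y\}
\]
consists of solutions of $(\Box-V)\Phi=0$. Its first seven generators span the tangent space to the family of solitons. So the Cauchy data of $\mathcal K$ on a slice $t=\mathrm{const}$ form the span of $\D\bW_p$ and $\bY_p^+$, where $p$ is the parameter of the soliton on that slice.

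A \emph{test functional} at $p$, with Schwartz profile $\chi=(\chi_0,\chi_1)$, is
\[
\Theta_p(f,g)=\int\lambda^{-\frac52}\chi_0\Big(\frac{x-y}\lambda\Big)f+\lambda^{-\frac32}\chi_1\Big(\frac{x-y}\lambda\Big)g\,dx .
\]
Put $\|\chi\|_*=\sum_{|\iota|\le2}\|\jb x\partial^\iota\chi\|_{L^1}$. In unit scale, if $I$ is an interval of length comparable to $1$ with endpoint $t$, then
\begin{equation}\label{landau}
|\Theta_p(r[t])|\lesssim\|\chi\|_*\sup_{I\times\operatorname{supp}\chi}\big(|r|+|\Box r|\big).
\end{equation}
Indeed, the right side bounds $\int\chi_1r\,dx$ and its second time derivative on $I$, hence also its first derivative.

Let $\Omega((f,g),(f',g'))=\int gf'-fg'$ and $a_p=(2\mu)^{-1}\Omega(\cdot,\bY_p^-)$. On the slice $t=t_0$ we have $|s|\le|v||z|$, so $\bY_p^\pm$ decay exponentially. Thus $a_p$ is a test functional whose profile depends smoothly on $v$. The form $\Omega$ is conserved by the equation linearized at a soliton. Hence, by \eqref{rest}, solutions $\psi$ of that equation satisfy
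\begin{equation}\label{alin}
\frac d{dt}a_{p(t)}(\psi[t])=\frac{\mu}{\gamma_v\lambda}\,a_{p(t)}(\psi[t]),
\end{equation}
where $p(t)$ is the parameter of the soliton. We also have
\begin{equation}\label{adual}
a_p(\bY_p^+)=1,\qquad a_p(\D\bW_p)=0 .
\end{equation}
The first identity follows from $\partial_t=\gamma_v(\partial_s-v\cdot\nabla_z)$ and $dx=dz/\gamma_v$ when $\lambda=1$. The second follows from \eqref{alin}, since tangent vectors grow at most linearly.

\section{The Stability of Multisolitons}\label{sec3}

We begin with three estimates for the free equation. In them all speeds are at most $\bar v$. The first is the reversed estimate of \cite{BG,C1}, in the form we need.

\begin{lem}\label{rev}
Let $y$ be a Lipschitz curve with $|\dot y|\le\bar v$, and fix $(t,x)$. Put $t'=t-|x-x'|$. The map $x'\mapsto\zeta=x'-y(t')$ is a bi-Lipschitz bijection of $\R^3$, with Jacobian $1-\dot y(t')\cdot\frac{x-x'}{|x-x'|}$, and $|x-x'|\simeq|x-y(t)-\zeta|$. Consequently
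\[
|\G F(t,x)|\lesssim\int\frac{\sup_{t'\le t}|F(t',y(t')+\zeta)|}{|x-y(t)-\zeta|}\,d\zeta .
\]
\end{lem}

\begin{proof}
The map is the identity minus a map with Lipschitz constant $\bar v<1$, and it sends $x$ to $x-y(t)$. Its differential is a rank one perturbation of the identity, with the stated determinant. Now change variables in $\G F$.
\end{proof}

The second is a version of \cite[Lemma 3.1]{C1} for curved world lines.

\begin{lem}\label{energy}
If $|\dot y|\le\bar v$ and $\bg(t)$ is supported in $|x-y(t)|\le\rho$, then
\[
\Big\|\int_IU(-t)\bg(t)\,dt\Big\|_\HH\lesssim\rho^{1/2}\|\bg\|_{L^2(I;\HH)} .
\]
\end{lem}

\begin{proof}
By the strong Huygens principle, $\jb{U(-t)\bg(t),U(-t')\bg(t')}_\HH=0$ when $(1-\bar v)|t-t'|>2\rho$. Expand the square and apply Schur's test.
\end{proof}

\begin{lem}\label{freeW}
For $\tau\ge0$, the first component of $U(\tau)\D\bW_p$ is bounded by a constant times
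\[
\frac{\lambda^{1/2}}{\lambda+\tau+|x-y|}\jb{\frac{(\tau-|x-y|)_+}{\lambda}}^{-2}.
\]
\end{lem}

\begin{proof}
Let $S$ be the soliton with $S[0]=\bW_p$. By $S=\G(S^5)$ and Duhamel's formula, the first component of $U(\tau)\bW_p$ is $\G(1_{t<0}S^5)(\tau,x)$. The change of variables of Lemma \ref{rev} along the line $vt$, followed by $e=x-\zeta$, turns this into
\[
\int_{|e|\ge\tau}\frac{\gamma_v\,W_p^5(x-e)}{4\pi|B_v(e-v\tau)|}\,de .
\]
On $|e|\ge\tau$ the kernel and its $v$-derivatives are $O(|e|^{-1})$, and $|\D W_p^5|\lesssim W_p^5$. In unit scale we are left with $\int_{|e|\ge\tau}|e|^{-1}\jb{x-e}^{-5}de$. This is $O(\jb x^{-1})$, and also $O(\tau^{-1}\jb{\tau-|x|}^{-2})$ when $|x|\le\tau$.
\end{proof}

\subsection{The bootstrap}

The data \eqref{data} have a continuous free evolution which is $O(\jb x^{-1})$ on bounded time intervals. Picard iteration gives a continuous solution with the same decay. It depends continuously on $b$ and persists as long as it stays bounded. Since $u^5\in L^\infty_{\rm loc}L^2$, it is the usual finite energy solution \cite{KM}.

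For each $j$, fix seven profiles in $C_c^\infty$ whose test functionals $\Theta^j_p$ are dual to $\D\bW_p$ when $v=v_j^0$. Define $p_j(t)$ by the implicit function theorem from
\begin{equation}\label{orth}
\Theta^j_{p_j(t)}\big(u[t]-\bW_{p_j(t)}\big)=e^{-(t-1)/\eps}\,\Theta^j_{p_j^0}\big(u[1]-\bW_{p_j^0}\big),\qquad p_j(1)=p_j^0 .
\end{equation}
For $t<1$, continue $p_j$ by uniform motion with constant scale. Let $m_j$ be as in \eqref{path}, and set
\begin{gather*}
W_j=W_{p_j(t)},\qquad \gamma_j=\gamma_{v_j},\qquad h=u-\sum_jW_j,\\
\bpsi_j=u[t]-\bW_{p_j(t)},\qquad a_j=a_{p_j}(\bpsi_j),\qquad a=(a_1,\dots,a_N).
\end{gather*}
The reference scale, the small parameter and the weight are
\[
\ell(t)=\lambda_1(t),\qquad q(t)=\frac{\ell(t)}t,\qquad w(t,x)=\frac{\ell(t)^{1/2}}{t+|x|}\,1_{t\ge1}.
\]

Fix $0<\sigma_0<2\nu(\mathbf v^0)<\sigma_1<1$. We assume on $[1,T]$ that, for all $j,k$,
\begin{gather}
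|v_j-v_j^0|+|\dot y_j-v_j^0|\le\eta_0,\tag{B1}\label{B1}\\
K^{-1}(t/t')^{\sigma_0}\le\lambda_j(t)/\lambda_k(t')\le K(t/t')^{\sigma_1}\quad(1\le t'\le t\le T),\tag{B2}\label{B2}\\
|m_j|\le Mq,\qquad |h|\le Mw\ \text{ on }\{|x-y_j|\le R\lambda_j\},\tag{B3}\label{B3}\\
|a|\le q.\tag{B4}\label{B4}
\end{gather}
The constant $\eta_0$ is so small that \eqref{B1} has these consequences: all speeds are at most $\bar v$; $|y_j-y_k|\simeq t$ for $j\ne k$; the matrices $\Theta^j_{p_j}(\D\bW_{p_j})$ are uniformly invertible; and $\sigma_0<2\nu(\mathbf v(t))<\sigma_1$.

The other constants are chosen in the order $K$; $\delta$ and $R$; $M$; $\eps_0$. Implicit constants may depend on $K$, but not on $R,M,\eps,T$. The letter $\kappa$ denotes a positive exponent, depending only on $\sigma_0,\sigma_1$, which may decrease from line to line. By \eqref{B2},
\begin{equation}\label{q}
\eps/t\lesssim q(t)\lesssim\eps t^{\sigma_1-1},\qquad q(t_2)\lesssim(t_1/t_2)^{1-\sigma_1}q(t_1)\quad(t_1\le t_2).
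\end{equation}
Thus a factor depending on $M$ can be absorbed in $q^\kappa$, and $q^\kappa$ is summable over dyadic times.

Take $\delta\leq 1$. By \eqref{landau}, applied to $\phi_\bff$, a test functional at $p_j^0$ takes a value $O(\eps)$ on $\bff$. The same is true on $\bW_{p_k^0}$ for $k\ne j$. By \eqref{adual}, $a(1)$ is therefore an affine function of $b$, with linear part close to the identity and constant part $O(\eps)$. We take $b$ in the ellipsoid
\[
\mathcal B=\{b:|a(1)|\le q(1)\}\subset\{|b|\lesssim\eps\}.
\]
Then the right side of \eqref{orth}, and $\lambda_j$ times its derivative, are $O(q)$. Since $\bY^+$ is Schwartz, the free wave $\phi$ with data $u[1]-\sum\bW_{p_j^0}$ satisfies
\begin{equation}\label{phi}
|\phi|\lesssim w,\qquad |\phi(t,x)|\lesssim(\delta+\sqrt\eps)\,\frac{\sqrt\eps}t\quad\text{for }t\ge1+\sqrt\eps .
\end{equation}

Let $F=u^5$ for $t\ge1$ and $F=\sum W_j^5$ for $t<1$. As in Lemma \ref{freeW}, Duhamel's formula reads $u=\phi+\G F$ for $t\geq 1$. Hence
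\begin{equation}\label{duh}
h=\phi+h_0+\sum_{j=1}^Nh_j,\qquad h_0=\G\Big(F-\sum_jW_j^5\Big),\qquad h_j=\G(W_j^5)-W_j .
\end{equation}
Where $y_j$ is the nearest center, $W_k\lesssim w$ for all $k\ne j$. Therefore, for $t\geq 1$,
\begin{equation}\label{source}
\Big|u^5-\sum_jW_j^5\Big|\lesssim\sum_jW_j^4\,(|h|+w)+(|h|+w)^5 .
\end{equation}

\subsection{Pointwise estimates}

\begin{lem}\label{global}
If $R$ is large enough, then $|h|\lesssim Mw$ on $[1,T]\times\R^3$. Moreover,
\begin{equation}\label{far}
\G\Big(\sum_{k\ne j}W_k^4w+w^5\Big)\lesssim q^\kappa w\qquad\text{if }|x-y_j(t)|\le q(t)^{1/2}t .
\end{equation}
\end{lem}

\begin{proof}
Fix $(t,x)$ and $k$. Put $\ell=\ell(t)$ and $d=|x-y_k(t)|$, so that $t+|x|\simeq t+d$.

By \eqref{path}, $h_k(t)$ is the first component of $-\int_1^tU(t-t')\lambda_k^{-1}m_k\cdot\D\bW_{p_k}\,dt'$. Lemma \ref{freeW} gives
\[
|h_k(t,x)|\lesssim\int_1^t\frac M{t'}\,\frac{\ell(t')^{1/2}}{\ell(t')+t-t'+d}\jb{\frac{((1-\bar v)(t-t')-d)_+}{\ell(t')}}^{-2}dt' .
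\]
For $t'\le t/2$ use $\ell(t')\lesssim(t'/t)^{\sigma_0}\ell$. For $t'\ge t/2$ the last factor has integral $O(\min(t,\ell+d))$. Both parts are $O(Mw)$.

Next consider the source $W_k^4w$, restricted to $|x'-y_k(t')|\ge\rho\lambda_k(t')$ with $\rho\ge0$. Let $\tau_i=2^{-i}t\geq 1$ and $\ell_i=\ell(\tau_i)$. For $\tau_i/2\le t'\le\tau_i$ this source is
\[
\lesssim\tau_i^{-1}\ell_i^{5/2}\,(\jb\rho\ell_i+|\zeta|)^{-4},\qquad \zeta=x'-y_k(t').
\]
By Lemma \ref{rev}, this piece contributes $\lesssim\ell_i^{1/2}q(\tau_i)\jb\rho^{-1}(\ell_i+d)^{-1}$. For $i\ge1$ we have $|x-x'|\ge t/2$, so $\ell_i+d$ can be replaced by $t+d$. By \eqref{B2} and \eqref{q},
\[
\sum_i\ell_i^{1/2}q(\tau_i)\lesssim\ell^{1/2}\eps t^{-\kappa}\lesssim\ell^{1/2}q^\kappa .
\]
Since also $q/(\ell+d)\le1/(t+d)$, we obtain
\begin{equation}\label{tail}
\G\big(1_{|x'-y_k|\ge\rho\lambda_k}W_k^4w\big)\lesssim\jb\rho^{-1}w,\qquad \G(W_k^4w)\lesssim q^\kappa w\quad\text{if }d\gtrsim t .
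\end{equation}

For $n>3$ one has $\G(1_{t'\ge1}(t'+|x'|)^{-n})\lesssim(t+|x|)^{-1}$. Indeed, d'Alembert's formula for radial sources gives the bound $|x|^{-1}\int_1^\infty\!\int_0^\infty(t'+r)^{1-n}\,dr\,dt'$. When $|x|\le t/2$, one has $t'+|x'|\ge t/2$ on the backward cone, which gives the bound $t^{2-n}$. Now $w^5\lesssim\ell^{1/2}\eps^2(t'+|x'|)^{2\sigma_1-5}$ for $t'\le t$, and $5-2\sigma_1>3$. So $\G(w^5)\lesssim\eps^2w$. Under the hypothesis of \eqref{far}, $t'+|x'|\ge\max(1,t-|x|)\gtrsim t$ on the cone, and we gain a further factor $t^{-\kappa}$. This proves \eqref{far}.

Finally, let $Q(T')=\sup_{1\le t\le T'}|h_0|/w$. It is continuous, because $h_0$ is continuous and $O(\jb x^{-5})$ on bounded time intervals, and $Q(1)=0$. In \eqref{source}, use \eqref{B3} for $|x-y_j|\le R\lambda_j$ and \eqref{tail} outside. This gives
\[
Q\lesssim M+R^{-1}Q+\eps^2(M+Q)^5 .
\]
For $R$ large and $\eps$ small, continuity yields $Q\lesssim M$.
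\end{proof}

We now describe $u$ near one soliton. For $k\ne j$, define the retarded time $t_{jk}=t_{jk}(t)<t$ by $t-t_{jk}=|d_{jk}|$, where $d_{jk}=y_j(t)-y_k(t_{jk})$. Set
\begin{equation}\label{Gamma}
r_{jk}=\gamma_k(t_{jk})\big(|d_{jk}|-v_k(t_{jk})\cdot d_{jk}\big),\qquad \Gamma_j(t)=\sum_{k\ne j}\frac{c_k(t_{jk})}{r_{jk}},\qquad c_k=\lambda_k^{1/2}.
\end{equation}
Condition \eqref{B1} gives $|d_{jk}|\simeq|y_j(t)-y_k(t)|$ and $t-t_{jk}\le\bar v(t+|t_{jk}|)+C$. Hence, with constants independent of $K$,
\begin{equation}\label{ret}
r_{jk}\simeq t,\qquad t_{jk}^+:=\max(t_{jk},1)\simeq t .
\end{equation}
In particular $c_j\Gamma_j\simeq q$.

\begin{lem}\label{local}
Fix $j$ and $t_*\in[1,T]$. Let $S$ be the soliton with $S[t_*]=\bW_{p_j(t_*)}$, and express $\psi=u-S$ and $F$ in its rest coordinates. Put $q=q(t_*)$ and $\Lambda=q^{-2/5}$. At points with $t\le T$ and $|s|,|z|\le3\Lambda$,
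\begin{equation}\label{rough}
1_{t\ge1}|\psi|+\jb z^4|F-W^5|\lesssim Mq\Big(1+\frac{|s|}{\jb z}\Big)^2 .
\end{equation}
At points with $1\le t\le T$ and $|s|,|z|\le\Lambda^{1/2}$,
\begin{equation}\label{loceq}
\psi=\G\big(1_{|z'|\le\Lambda}(F-W^5)\big)+c_j(t_*)\big(\phi(t,x)+\sqrt3\,\Gamma_j(t_*)\big)+O(q^{1+\kappa}).
\end{equation}
\end{lem}

\begin{proof}
Put $\ell=\ell(t_*)$ and $\tau=|t-t_*|/\ell\lesssim|s|+|z|$. By \eqref{B3}, in unit scale the scales and velocities of $W_j$ and $S$ differ by $O(Mq\tau)$. Their centers differ by $O(Mq(\tau+\tau^2))$, which is small. Hence
\[
|W_j-S|\lesssim Mq\big(\tau\jb z^{-1}+(\tau+\tau^2)\jb z^{-2}\big).
\]
In this region the other solitons are $O(q)$, and $h=O(Mq)$ by Lemma \ref{global}. The right side of \eqref{rough} is $O(W)$, so \eqref{rough} follows.

For \eqref{loceq}, write in the original coordinates
\[
u-S=\phi+\sum_{k\ne j}\G(W_k^5)+\G\Big(F-\sum_{k\ne j}W_k^5-S^5\Big).
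\]
In the last term, the $W_k^5$ contribute $O(q^5\Lambda^2)$ from $|z'|\le\Lambda$, in rest coordinates. On $|z'|>\Lambda$ the source is at most $C_M(W_j^5+S^5+\sum_{k\ne j}W_k^4w+w^5)$, by \eqref{source}. On this part of the backward cone, $|x-x'|\gtrsim\Lambda\ell$, and $W_j^5+S^5\lesssim\ell^{5/2}|x-x'|^{-5}$ by Lemma \ref{rev}. So the first two terms contribute $O(C_M\Lambda^{-3})=O(q^{1+\kappa})$ in rest coordinates. The others are covered by \eqref{far}.

To evaluate $\G(W_k^5)$, apply Lemma \ref{rev} along $y_k$. The region $|\zeta|\ge\Lambda\ell$, where $W_k^5\lesssim\ell^{5/2}|\zeta|^{-5}$, contributes $O(\Lambda^{-2}\ell^{1/2}/t_*)$. If $|\zeta|\le\Lambda\ell$, then $t'=t_{jk}+O(\Lambda\ell)$ and $x-x'=d_{jk}+O(\Lambda\ell)$, with $t_{jk},d_{jk}$ taken at $t_*$. By \eqref{B3} and \eqref{ret}, we may freeze $\lambda_k$, $v_k$, the Jacobian and $|x-x'|$, with relative error $O(Mq\Lambda)$. Then \eqref{ints} gives
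\[
\G(W_k^5)(t,x)=\sqrt3\,c_k(t_{jk})\,r_{jk}^{-1}\,(1+O(q^\kappa)).\qedhere
\]
\end{proof}

\subsection{Modulation and local decay}

By \eqref{path},
\begin{equation}\label{psieq}
\partial_t\bpsi_j=\mathcal A\bpsi_j+(0,u^5-W_j^5)-\lambda_j^{-1}m_j\cdot\D\bW_{p_j}.
\end{equation}

We first treat an initial layer, without using the bootstrap assumptions. Let $S_k$ be the solitons with data $\bW_{p_k^0}$, and let $r=u-\sum S_k$. In unit scale, $|\phi|\lesssim\eps$, and $|\Box r|\lesssim|r|+\eps$ as long as $|r|\le1$. Fix $L'\geq 1$. For small $\eps$, Gronwall's inequality shows that $u$ exists up to time $1+(L'+1)\eps$, with $|r|+|\Box r|\le C_{L'}\eps$. By \eqref{landau} and the implicit function theorem, \eqref{orth} determines $p_j(t)$ within $O_{L'}(\eps)$ of the parameter of $S_j$, in unit scale. Differentiating \eqref{orth} and using \eqref{psieq}, we get
\begin{equation}\label{layer}
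|m_j|+\lambda_j^{1/2}\|h\|_{L^\infty}\le C_{L'}\eps,\qquad 1\le t\le1+L'\eps .
\end{equation}
The same bound holds for test functionals of $\bpsi_j$ with $\|\chi\|_*\leq 1$.

\begin{lem}\label{mod}
On $[1,T]$, every test functional satisfies $|\Theta_{p_j}(\bpsi_j)|\lesssim Mq\|\chi\|_*$. Moreover,
\begin{equation}\label{modeq}
|m_j|\lesssim q+|\widetilde\Theta^j_{p_j}(\bpsi_j)|,\qquad \lambda_j\dot a_j=\frac\mu{\gamma_j}a_j+O(M^2q^2).
\end{equation}
Here $\widetilde\Theta^j$ is a vector of test functionals with $\|\chi\|_*\lesssim1$, supported in the union of the supports of the profiles of $\Theta^j$.
\end{lem}

\begin{proof}
In view of the initial layer, for the first claim we may assume $t-\lambda_j(t)\ge1$. Let $S_k$ be the solitons with $S_k[t]=\bW_{p_k(t)}$. By \eqref{B3} and Lemma \ref{global}, $r=u-\sum S_k$ satisfies $|r|+|\Box r|\lesssim Mq$ in unit scale on the preceding unit time interval. Apply \eqref{landau}, and note that $|\bW_{p_k}|\lesssim q\jb x$ for $k\ne j$ in the unit scale of $p_j$.

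Now differentiate \eqref{orth} and $a_j$, using \eqref{psieq}, and multiply by $\lambda_j$. The terms nonlinear in $u-W_j$ are $O(M^2q^2)$, since $|u-W_j|\lesssim\min(1,Mq\jb x)$ in unit scale. So are the products of $m_j$ with test functionals of $\bpsi_j$. The remaining linear terms give \eqref{modeq}, by the invertibility of $\Theta^j(\D\bW)$ and by \eqref{alin}, \eqref{adual}.
\end{proof}

\begin{lem}\label{improve}
If $M$ is large and $\eps$ is small, then \eqref{B3} holds with $M/2$ in place of $M$.
\end{lem}

\begin{proof}
Let $\eta>0$ be small. Let $a'_p$ be $a_p$ with its profile smoothly cut off to $|x|\le R_1$. We take $R_1\ge R$ so large that the discarded part has $\|\cdot\|_*\le\eta$ and that the profiles of $\Theta^j$ are supported in $|x|\le R_1$. Let $R_2$ be a large multiple of $R_1$, and let $L>2R_2$ be given by Theorem \ref{lin} for $\eta$ and $R_2$. Constants $C_L$ may depend on these choices, but not on $M$ or $\eps$.

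Fix $j$ and $t\le T$. By \eqref{layer} we may assume $t\ge1+L'\eps$, with $L'$ large in terms of $L$. Apply Lemma \ref{local} with $t_*=t-L\gamma_j(t)\lambda_j(t)$. The point $(t,y_j(t))$ has rest coordinates $(L,0)+O_L(Mq)$. The set
\[
\mathcal C=[t-\lambda_j(t),t]\times\{|x-y_j(t)|\le R_1\lambda_j(t)\}
\]
is thus contained in $\{|s-L|\le R_2,\ |z|\le R_2\}$. Let $\mathcal P$ be the part of the causal past of $\mathcal C$ on which $s\ge0$. It has size $O(L)$, and it lies between the times $1$ and $t$.

By \eqref{loceq}, \eqref{rough} and \eqref{phi}, on $\mathcal P$ we have
\begin{equation}\label{split}
\psi=\G(1_{s'\ge0}V\psi)+g+g',\qquad g=\G\big(1_{s'<0,\,|z'|\le\Lambda}(F-W^5)\big),\qquad|g'|\lesssim q .
\end{equation}
The bound on $g'$ does not involve $M$, because the nonlinear terms are $O_L(M^2q^2)$. We claim that
\begin{equation}\label{gbound}
|g(s,z)|\lesssim Mq\,\frac{\jb z}{\jb z+s}\qquad\text{on }\mathcal P .
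\end{equation}
If $|z|\le s$, the sources in $g$ have $|z-z'|\ge s$ and $|s'|=|z-z'|-s\le|z'|$. By \eqref{rough} they are $O(Mq\jb{z'}^{-4})$, so $|g|\lesssim Mq/\jb s$. If $|z|\ge s$, the sources in $\G(1_{s'\ge0}V\psi)$ have $0\le s'\le|z'|$. Then this term and $\psi$ are both $O(Mq)$, and \eqref{split} gives $|g|\lesssim Mq$. This proves \eqref{gbound}.

Extend $g$ and $g'$ by zero outside $\mathcal P$. By causality, $\psi$ equals on $\mathcal P$ the sum of the solutions of \eqref{volterra} with these two inputs. The second is $O_L(q)$ by Gronwall's inequality, and Theorem \ref{lin} applies to the first. So there is $\Phi\in\mathcal K$ such that $r=\psi-\Phi$ satisfies
\[
|r|+|\Box r|\lesssim E:=(\eta M+C_L)q\qquad\text{on }\mathcal C .
\]
Here we also used $(\Box-V)r=O_L(M^2q^2)$.

By \eqref{rough}, the coefficients of $\Phi$ are $O_L(Mq)$. So is the difference between $p_j(t)$ and the parameter of $S$ at time $t$. By Taylor's formula, in unit scale and for $|x|\le R_1$,
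\[
\bpsi_j(t)=\mathbf P+r[t]+O_L(M^2q^2),\qquad\mathbf P\in\operatorname{span}\{\D\bW_{p_j(t)},\bY^+_{p_j(t)}\}.
\]
For small $\eta$, the eight functionals $\Theta^j,a'$ are uniformly invertible on this span, by \eqref{adual}. Their values on $\bpsi_j$ are $O(q+\eta Mq)$, by \eqref{orth}, \eqref{B4} and Lemma \ref{mod}. Their values on $r[t]$ are $O(E)$, by \eqref{landau}. Hence the coefficients of $\mathbf P$ are $O(E)$.

It follows that $\widetilde\Theta^j(\bpsi_j)=O(E)$, and that $\lambda_j^{1/2}|u-W_j|\lesssim E$ for $|x-y_j|\le R\lambda_j$. By \eqref{modeq}, we obtain $|m_j|/q+|h|/w\lesssim\eta M+C_L$ there. The implicit constant does not depend on $\eta$. Choose $\eta$ small and then $M$ large.
\end{proof}

\subsection{Velocities and scales}

The bound \eqref{B3} only gives $|\dot v_j|+|\dot\lambda_j|/\lambda_j\lesssim M/t$, which is not integrable. We gain a power of $q$ by averaging over longer windows.

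\begin{lem}\label{motion}
For $1\le t_1\le t_2\le T$,
\begin{gather}
|v_j(t_2)-v_j(t_1)|\le q(t_1)^\kappa,\label{vl}\\
\log\frac{c_j(t_2)}{c_j(t_1)}=\int_{t_1}^{t_2}\frac{\Gamma_j}{\gamma_jc_j}\,dt+O\big((\delta+\eps^\kappa)t_1^{-\kappa}\big).\label{cl}
\end{gather}
\end{lem}

\begin{proof}
We use the notation of Lemma \ref{local} and put $J=q^{-1/10}$. Suppose first that the box $|s|,|z|\le4J$ lies between the times $1+\sqrt\eps$ and $T$.

\emph{Step 1: expansion.} Write the world line $(t,y_j(t))$ in rest coordinates as $(s,\beta(s))$, with $t=t(s)$. Put $1+\alpha(s)=\lambda_j(t(s))/\lambda_j(t_*)$. By \eqref{B3},
\[
\alpha(0)=0,\qquad|\alpha'|\lesssim Mq,\qquad|\beta|\lesssim MqJ^2 .
\]
Let $S'$ be the soliton with data $\bW_{p_j(t(s))}$ at time $t(s)$. The point $(s,z)$ is spacelike to $(s,\beta(s))$. So \eqref{rough}, applied at time $t(s)$, gives $u=S'+O(Mq)$ at $(s,z)$. On the slice of rest time $s$, the soliton $S'$ has scale $1+\alpha(s)$, center $\beta(s)$ and velocity $O(MqJ)$. Since $B_v=I+O(|v|^2)$ and $M^2q^2J^4\le q$, Taylor's formula gives in the box
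\begin{equation}\label{exp}
\psi(s,z)=\alpha(s)Z(z)-\beta(s)\cdot\nabla W(z)+O(Mq).
\end{equation}

\emph{Step 2: the center.} Let $\chi$ be a radial cutoff with $0\le\chi\le1$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. Put $P(s)=\int\psi\,\chi(z/J)\nabla W\,dz$. The function $H(\chi(\cdot/J)\nabla W)$ is $O(J^{-4})$ and is supported in $J\le|z|\le2J$. There $\psi=O(Mq)$ for $|s|\le J$. Since $(\Box-V)\psi=O(W^3\psi^2)$,
\[
|P''(s)|\lesssim MqJ^{-1}+M^2q^2J^4\lesssim MqJ^{-1},\qquad|s|\le J .
\]
By \eqref{exp} and parity, $P=-k_J\beta+O(MqJ)$, where $k_J=\frac13\int\chi(z/J)|\nabla W|^2\simeq1$. Hence $\beta$ is within $O(MqJ)$ of an affine function on $|s|\le J$. In the original coordinates:
\begin{equation}\label{straight}
y_j\text{ is within }O(MqJ\ell)\text{ of an affine function on }|t-t_*|\le\tfrac12J\lambda_j(t_*).
\end{equation}

\emph{Step 3: the scale.} Let $|s|,|z|\le J$ in \eqref{loceq}. By \eqref{rough}, the region $J\le|z'|\le\Lambda$ contributes $O(MqJ^{-2})$. On $|z'|\le J$, replacing $F-W^5$ by $V\psi$ costs $O(M^2q^2J^4)$. Denote spherical means in $z$ by a bar. Then, by \eqref{phi},
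\begin{equation}\label{bar}
\bar\psi-\G(1_{|z'|\le J}V\bar\psi)=\sqrt3\,c_j\Gamma_j(t_*)+O(q\omega),\qquad\omega:=\delta t_*^{-\sigma_0/2}+q^\kappa .
\end{equation}
Also $\bar\psi=\alpha Z+O(Mq)$, by \eqref{exp}. Multiply \eqref{bar} by $VZ$ and integrate over $|z|\le J$. In the first term insert
\[
Z(z')=\int_{|z|\le J}\frac{VZ(z)}{4\pi|z-z'|}\,dz+O(J^{-3}).
\]
Up to $O(MqJ^{-2})$, the left side becomes $I'(s)$, where
\[
I(s)=\iint_{|z|,|z'|\le J}\frac{VZ(z)\,V(z')}{4\pi|z-z'|}\int_{s-|z-z'|}^s\bar\psi(s',z')\,ds'\,dz\,dz' .
\]
In this integral $\bar\psi(s',z')=\alpha(s)Z(z')+O(Mq\jb z)$. Both $\jb zVZ$ and $V$ are integrable. Therefore
\[
I(s)=\frac{n_J^2}{4\pi}\,\alpha(s)+O(Mq),\qquad n_J=\int_{|z|\le J}VZ=2\pi\sqrt3+O(J^{-2}).
\]
Integrating $I'=\sqrt3\,n_Jc_j\Gamma_j(t_*)+O(q\omega)$ gives $\frac12\alpha(s)=s\,c_j\Gamma_j(t_*)+O(Jq\omega)$. Moreover $t(s)-t_*=\gamma_j\lambda_j(t_*)(s+O(MqJ^2))$, and $\Gamma_j/(\gamma_jc_j)\simeq1/t$ changes by a factor $1+O(q^\kappa)$ across the window. So, for $t=t_*+\frac14J\lambda_j(t_*)$,
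\begin{equation}\label{onestep}
\log\frac{c_j(t)}{c_j(t_*)}=\int_{t_*}^t\frac{\Gamma_j}{\gamma_jc_j}\,dt'+O\Big(\omega\,\frac{t-t_*}{t_*}\Big).
\end{equation}

\emph{Step 4: summation.} Divide $[t_1,t_2]$ into consecutive windows $[t_*,t_*+\frac14J\lambda_j(t_*)]$. Steps 1--3 apply except on two end pieces, of logarithmic length $O(q(t_1)^{1/2})$. On these we use \eqref{B3}. Summing \eqref{onestep} gives \eqref{cl}.

By \eqref{straight}, the mean values of $\dot y_j$ on adjacent windows differ by $O(Mq)$. A dyadic time interval contains $O(1/(qJ))$ windows, so the total change on it is $O(M/J)$. This is summable by \eqref{q}. On each window, $v_j$ differs from the mean of $\dot y_j$ by $O(MqJ)$. This proves \eqref{vl}.
\end{proof}

\begin{lem}\label{scales}
If $K$ is large and $\delta,\eps$ are small, then \eqref{B1} and \eqref{B2} hold with strict inequalities. If the bootstrap assumptions hold on $[1,\infty)$, then the $v_j(t)$ converge and \eqref{law} holds.
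\end{lem}

\begin{proof}
The improvement of \eqref{B1} and the convergence of $v_j$ follow from \eqref{vl} and \eqref{B3}. Let $\mathbf v^*=\mathbf v(T)$, understood as a limit if $T=\infty$. Let $\nu,\xi,\theta_{jk},\gamma_j^*$ refer to $\mathbf v^*$. In the rest of this proof all constants are independent of $K$, since $\delta$ and $\eps$ are small in terms of $K$.

We have $v_j(t)=v_j^*+O(t^{-\kappa})$ and $y_j(t)=tv_j^*+O(t^{1-\kappa})$. Consider the straight lines $tv_j^*$ and $tv_k^*$. In the rest frame of the second, the point of proper time $\tau$ on the first has time $\tau\cosh\theta_{jk}$ and distance $\tau\sinh\theta_{jk}$. Its retarded proper time is thus $\tau e^{-\theta_{jk}}$. The function $t'\mapsto t-t'-|x-y(t')|$ decreases at a rate at least $1-\bar v$, so retarded times are stable under perturbation of the curves. Hence
\begin{equation}\label{geom}
t_{jk}^+=\frac{\gamma_k^*}{\gamma_j^*}e^{-\theta_{jk}}t+O(t^{1-\kappa}),\qquad\gamma_jr_{jk}=t\sinh\theta_{jk}+O(t^{1-\kappa}).
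\end{equation}

Let $E_j(t)=\log c_j(t)-\int_1^t\Gamma_j/(\gamma_jc_j)$. By \eqref{cl}, $|E_j(T)-E_j(t)|\le t^{-\kappa}$, where $E_j(\infty)$ is a limit. Set
\[
f_j(t)=\frac{c_j(t)\,e^{E_j(T)-E_j(t)}}{\sqrt\eps\,\xi_j\,(t/\gamma_j^*)^\nu}.
\]
Then $f_j(1)\simeq1$ and $t\dot f_j/f_j=t\Gamma_j/(\gamma_jc_j)-\nu$. By \eqref{Gamma}, \eqref{ret}, \eqref{geom} and \eqref{nu}, this takes the form
\begin{equation}\label{delay}
t\dot f_j=\sum_{k\ne j}P_{jk}(t)f_k(t_{jk}^+)-\nu f_j,\qquad P_{jk}\simeq1,\qquad\Big|\sum_{k\ne j}P_{jk}-\nu\Big|\le C_0t^{-\kappa}.
\end{equation}
This is the rigorous form of \eqref{panto}.

Since $P_{jk}>0$, the system obeys a comparison principle. The bounded increasing function $B(t)=\exp(C_0\int_1^t\tau^{-1-\kappa}d\tau)$ is a supersolution, and $1/B$ is a subsolution. Thus $f_j\simeq1$, that is, $\lambda_j(t)\simeq\eps t^{2\nu}$. This improves \eqref{B2} if $K$ is large.

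Now let $T=\infty$. Put $f^+=\limsup\max_jf_j$ and $g_j=f^+-f_j\ge-o(1)$. Choose $C_1>1$ with $t_{jk}^+\ge t/C_1$. Comparison from time $t$ onwards shows that
\begin{equation}\label{window}
\min_j\ \min_{[t/C_1,t]}g_j\le o(1),\qquad t\to\infty .
\end{equation}
By \eqref{delay}, $t\dot g_j+\nu g_j=\sum_{k\ne j}P_{jk}g_k(t_{jk}^+)+o(1)$. Suppose that $g_k(t_n)\ge\eta>0$ for some $k$ and some $t_n\to\infty$. The equation for $g_k$ gives $g_k\gtrsim\eta$ on $[t_n,2C_1^2t_n]$. The other equations then give $g_j\gtrsim\eta$ on $[2C_1t_n,2C_1^2t_n]$ for all $j$. This contradicts \eqref{window}. Hence $f_j\to f^+$ for every $j$, which is \eqref{law} with $A=(f^+)^2$.
\end{proof}

\subsection{Global existence and scattering}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $b\in\mathcal B$, let $T(b)$ be the supremum of the times $T\ge1$ such that $u$ and the $p_j$ exist and satisfy \eqref{B1}--\eqref{B4} on $[1,T]$. It is well defined by \eqref{layer}.

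Suppose $T(b)<\infty$. By Lemma \ref{global}, $u$ stays bounded and extends past $T(b)$. By Lemma \ref{mod}, the Jacobian of \eqref{orth} stays invertible, so the $p_j$ extend as well. By Lemmas \ref{improve} and \ref{scales}, \eqref{B1}--\eqref{B3} are strict. Therefore $|a|=q$ at $T(b)$. Whenever $|a|=q$, \eqref{modeq} and $|\dot q|/q\lesssim Mq/\ell$ give
\[
\frac d{dt}\frac{|a|^2}{q^2}\ge\frac{c-CM^2q}\ell>0 .
\]
So $T(b)$ is continuous where it is finite, and $T(b)=1$ on $\partial\mathcal B$. If it were finite on all of $\mathcal B$, then $a(1)/q(1)\mapsto(a/q)(T(b))$ would retract the closed unit ball onto its boundary. Hence $T(b)=\infty$ for some $b$, which we call $b(\bff)$. Lemmas \ref{motion} and \ref{scales} give the assertions on the parameters.

It remains to prove scattering. Let $\mathbf h=u[t]-\sum\bW_{p_j(t)}$. By \eqref{path}, \eqref{source} and Lemma \ref{global},
\[
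\partial_t\mathbf h-\mathcal A\mathbf h=\sum_j\bg_j+(0,O(M^5w^5)).
\]
With $\rho=\ell+|x-y_j|$, the pair $\bg_j=(g_{j0},g_{j1})$ satisfies
\[
\rho^{-1}|g_{j0}|+|\nabla g_{j0}|+|g_{j1}|\lesssim Mt^{-1}\ell^{1/2}\rho^{-2}.
\]
On a subinterval of $[t,2t]$, split $\bg_j$ smoothly into dyadic shells around $y_j$. The piece at radius $\rho$ has $\HH$-norm $O(Mt^{-1}(\ell/\rho)^{1/2})$. By Lemma \ref{energy}, each of the $O(|\log q|)$ pieces with $\rho\le t$ contributes $O(Mq^{1/2})$ to the Duhamel integral. The pieces with $\rho\ge t$ have total $L^1\HH$-norm $O(Mq^{1/2})$, and $\|w^5\|_{L^1L^2}\lesssim q^{5/2}$.

Thus the oscillation of $U(-t')\mathbf h(t')$ on $[t,2t]$ is at most $q(t)^{1/3}$. By \eqref{q}, it converges in $\HH$ at the rate $(\eps/t)^\kappa$. Since $\|\mathbf h(1)\|_\HH\lesssim\sqrt\eps$, we obtain \eqref{scat} and the bound on $u_L$.
\end{proof}

\subsection{Unstable directions}

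\begin{proof}[Proof of Theorem \ref{thm2}]
Let $u$ be the solution just constructed, and let $\tilde u$ be another finite energy solution. Put
\[
d=\tilde u-u,\qquad\bd(t)=d[t],\qquad A_j(t)=a_{p_j(t)}(\bd(t)).
\]
Fix $L\ge1$. We claim that if $\eps$ and $\|\bd(t)\|_\HH$ are small in terms of $L$, then $\tilde u$ exists up to $t'=t+L\ell(t)$ and
\begin{equation}\label{step}
\Big\|\bd(t')-\sum_je^{\mu_jL}A_j(t)\bY^+_{p_j(t')}\Big\|_\HH\le C_2L\|\bd(t)\|_\HH .
\end{equation}
Here $\mu_j=\mu\ell(t)/(\gamma_j\lambda_j)(t)\simeq1$, and $C_2$ does not depend on $L$.

Let $S_j$ be the soliton with $S_j[t]=\bW_{p_j(t)}$, and put $V_j=5S_j^4$. By Lemma \ref{global} and \eqref{B3}, $u-\sum S_j\to0$ in $L^5([t,t'];L^{10})$ as $\eps\to0$, uniformly in $t$. Apply the $L^5L^{10}$ Strichartz estimate on $O_L(1)$ subintervals. It shows that $\tilde u$ exists on $[t,t']$, that $\|d\|_{L^5L^{10}}\le C_L\|\bd(t)\|_\HH$, and that $(\Box-\sum V_j)d$ has $L^1L^2$-norm $o(\|\bd(t)\|_\HH)$.

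Let $d_0$ and $d_j$ solve $\Box d_0=0$ and $(\Box-V_j)d_j=0$ with data $\bd(t)$. Applying $\Box-\sum V_j$ to $d_0+\sum_j(d_j-d_0)$ gives $-\sum_{j\ne k}V_k(d_j-d_0)$. This is also $o(\|\bd(t)\|_\HH)$ in $L^1L^2$. To see it, recall that $d_j-d_0$ has source $V_jd_j$ and zero data. Split each potential into a part supported in $|x-y_j|\le q^{-1/2}\ell$ and a part which is $o(1)$ in $L^{5/4}L^{5/2}$. The first parts do not interact, by finite speed of propagation. Hence
\[
\bd(t')=d_0[t']+\sum_j(d_j-d_0)[t']+o(\|\bd(t)\|_\HH).
\]
Lemma \ref{growth}, applied to each $d_j$, now gives \eqref{step}.

Choose $C_3$ with $\|\sum A_j\bY^+_{p_j}\|_\HH\le\frac14C_3|A|$ for all $A\in\R^N$. Fix $L$ so large that $L^{-1}\min_je^{\mu_jL}$ is always large in terms of $C_2$ and $C_3$. By \eqref{step} and \eqref{adual}, as long as $\bd(t)$ is small, the cone condition $\|\bd\|_\HH\le C_3|A|$ passes from $t$ to $t'$, and
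\[
2|A(t)|\le|A(t')|\le C_L|A(t)| .
\]
Let $\eta>0$ be small, and suppose that $\bd(1)$ lies in the cone with $0<|A(1)|\le\eta$. Then at some later time $t$ we have $|A|\ge\eta$ and $\|\bd\|_\HH\lesssim\eta$.

We show that $\operatorname{dist}(\tilde u[t],\mathcal S)\gtrsim\eta$ at that time, if $\eta$ is small and $\eps$ is small in terms of $\eta$. Suppose that $\sum\bW_{\tilde p_k}\in\mathcal S$ is at distance $\eta'\le\eta$ from $\tilde u[t]$. Then it is within $O(\eta)$ of $\sum\bW_{p_j(t)}$. After relabelling, each $\tilde p_j$ is close to $p_j(t)$ in unit scale. Indeed, take a sequence with $\eta,\eps\to0$, and pass to weak limits in the unit scale of $p_j(t)$. The limit is a single soliton, so some $\tilde p_k$ stays in a compact set. These $N$ frames diverge from each other, so there is exactly one such $k$ for each $j$, and it has the same limit.

The vectors $\D\bW_{p_j}$ are independent, and almost orthogonal for different $j$. Hence $\tilde p_j-p_j=O(\eta)$ in unit scale. Applying $a_{p_j}$ and using \eqref{adual}, we find
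\[
\eta\le|A|\lesssim\eta'+\eta^2+\eps^\kappa .
\]
Thus $\eta'\gtrsim\eta$.

If $\tilde u$ has the data \eqref{data} with $b\ne b(\bff)$ small, then $\bd(1)$ is a nonzero element of the cone. This proves the second assertion, with $\eta_*$ a small multiple of $\eta$. Next let $\tilde u$ correspond to $\bff'$ and $b(\bff')$, and suppose that $|b(\bff)-b(\bff')|>C\|\bff-\bff'\|_\HH$ with $C$ large. Again $\bd(1)$ is a small nonzero element of the cone. But $\tilde u$ stays within $2\eps^\kappa$ of $\mathcal S$ by Theorem \ref{thm1}, a contradiction.
\end{proof}

\section{Appendix: Linear Theory}

\subsection{Resolvent estimates}

Let $E_+=\jb x^{-7/4}L^2$ and $E_-=\jb x^{9/4}L^2$. Multiplication by $V$ maps $E_-$ to $E_+$. For $\operatorname{Re}\zeta\ge0$, let $G_\zeta$ be convolution with $e^{-\zeta|x|}/(4\pi|x|)$. It is a Hilbert--Schmidt operator from $E_+$ to $E_-$, continuous in $\zeta$.

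We use the limiting absorption principle and the absence of positive eigenvalues \cite{Ag,Kato} in the following form. One has $\|G_\zeta\|_{E_+\to E_-}\lesssim\jb\zeta^{-1}$. Moreover, $(H+\zeta^2)^{-1}:E_+\to E_-$ is uniformly bounded for $\operatorname{Re}\zeta>0$ outside any neighbourhood of $\{0,\mu\}$. The argument near $\zeta=0$ below is a variant of the threshold analysis of Jensen and Kato \cite{JK}.

Fix five functions in $C_c^\infty$ dual to $Y,Z,\partial_iW$. They define a bounded decomposition of $E_-$,
\begin{equation}\label{dec}
\varphi=aY+\alpha Z+\beta\cdot\nabla W+\varphi^\perp,
\end{equation}
in which $\varphi^\perp$ is annihilated by all five.

\begin{lem}\label{res}
If $\operatorname{Re}\zeta>0$, $\zeta\ne\mu$ and $\varphi=(H+\zeta^2)^{-1}f$, then
\[
|\zeta-\mu||a|+|\zeta||\alpha|+|\zeta|^2|\beta|+\|\varphi^\perp\|_{E_-}\lesssim\|f\|_{E_+}.
\]
\end{lem}

\begin{proof}
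Away from $0$ and $\mu$, this follows from the resolvent bound and the identity $\zeta^2\int\varphi\chi=\int f\chi-\int\varphi H\chi$ for $\chi\in C_c^\infty$. Near $\mu$, the function $\varphi-(\zeta^2-\mu^2)^{-1}(\int fY)Y$ is $O(\|f\|_{L^2})$ in $L^2$.

Near $0$, put $\varphi_1=aY+\varphi^\perp$. From $\varphi=G_\zeta(V\varphi+f)$ we get
\begin{equation}\label{grushin}
(I-G_\zeta V)\varphi_1+(\zeta\alpha)\frac{(G_0-G_\zeta)VZ}\zeta+(\zeta^2\beta)\cdot\frac{(G_0-G_\zeta)\nabla(W^5)}{\zeta^2}=G_\zeta f .
\end{equation}
The functions $(1-e^{-\tau})/\tau$ and $((1+\tau)e^{-\tau}-1)/\tau^2$ are bounded for $\operatorname{Re}\tau\ge0$, with limits $1$ and $-\frac12$ at $0$. So, as $\zeta\to0$, the two fractions in \eqref{grushin} converge boundedly and pointwise, hence in $E_-$, to
\[
\frac1{4\pi}\int VZ=\frac{\sqrt3}2\qquad\text{and}\qquad\Xi=-\frac1{8\pi}\,\frac x{|x|}*W^5 .
\]
The left side of \eqref{grushin}, as an operator on $(\varphi_1,\zeta\alpha,\zeta^2\beta)$, therefore converges in norm to
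\[
(\varphi_1,\alpha',\beta')\mapsto(I-G_0V)\varphi_1+\tfrac{\sqrt3}2\alpha'+\beta'\cdot\Xi .
\]
This operator has closed range because $G_0V$ is compact. It is also injective. Indeed, integration against $VZ$ or $V\partial_iW$ annihilates the range of $I-G_0V$, while
\[
\int VZ\ne0,\qquad\int\Xi\,VZ=0=\int V\partial_iW,\qquad\int\Xi_k\,V\partial_iW=\frac{\delta_{ik}}3\int W^6 .
\]
So an element of the kernel has $\alpha'=0$, $\beta'=0$ and $\varphi_1=G_0V\varphi_1$. As $E_+\subset L^{6/5}$, we have $\varphi_1\in\dot H^1$. By Lemma \ref{spec} and \eqref{dec}, $\varphi_1=0$. The limit operator is thus bounded below, and so is the operator in \eqref{grushin} for small $\zeta$.
\end{proof}

\subsection{Local decay}

For a bounded Borel function $g$ supported in $s\ge0$, iteration gives a unique solution of
\begin{equation}\label{volterra}
\psi=g+\G(V\psi),\qquad\psi=0\ \text{ for }s<0,
\end{equation}
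which is bounded on bounded time intervals.

\begin{thm}\label{lin}
Let $\eta,R>0$. For all sufficiently large $L$ the following holds. If $|g(s,z)|\le\jb z/(\jb z+s)$, then there is $\Phi\in\mathcal K$ such that $|\psi-\Phi|\le\eta$ almost everywhere on $\{|s-L|\le R,\ |z|\le R\}$.
\end{thm}

\begin{proof}
All Sobolev spaces in $s$ below consist of functions on $\R$ supported in $s\ge0$. For $f\in L^2_sE_+$, let $\varphi$ solve $(\Box-V)\varphi=f$ with zero data. Decompose $\varphi(s)$ as in \eqref{dec}, and set
\[
\mathcal Nf=(\dot a-\mu a,\ \dot\alpha,\ \ddot\beta,\ \varphi^\perp).
\]
For large $\operatorname{Re}\zeta$, the Laplace transform of $\varphi$ is $(H+\zeta^2)^{-1}\hat f(\zeta)$. By Lemma \ref{res}, $\mathcal N$ is given by a multiplier which is bounded and holomorphic on $\operatorname{Re}\zeta>0$; the singularity at $\mu$ is removable. By the Paley--Wiener theorem, $\mathcal N$ is bounded from $H^3_sE_+$ to $H^3_s(\R^5\times E_-)$. In the same way, the bound on $G_\zeta$ shows that $\G V$ is bounded from $H^n_sE_-$ to $H^{n+1}_sE_-$.

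Let $g_i=(\G V)^ig$. Each $g_i$ satisfies the bound assumed on $g$, up to a constant. This is clear for $|z|\ge s/2$. For $|z|\le s/2$, we have $\jb{z'}+s'\ge s/2$ on the backward cone, and $\int\jb{z'}^{-3}|z-z'|^{-1}dz'\lesssim1$.

The common majorant belongs to $L^2_sE_-$. By the energy inequality, $g_1$ is bounded in $H^1_{\rm loc}(\R^{1+3})$. So, as $g$ varies, $g_1$ stays in a compact subset of $L^2_sE_-$. Consequently $Vg_4$ stays in a compact subset of $H^3_sE_+$.

Now $\psi=g_0+\dots+g_4+\varphi$, where $\varphi$ is the solution above with $f=Vg_4$. The terms $g_i$ are $O(\jb R/L)$ on the set in the statement. Let $I=[L-R,L+R]$. By compactness, the $H^3(I)$-norms of $f$ and $\mathcal Nf$ tend to zero as $L\to\infty$, uniformly in $g$. Put
\[
\Phi=a(L)e^{\mu(s-L)}Y+\alpha(L)Z+\big(\beta(L)+(s-L)\dot\beta(L)\big)\cdot\nabla W .
\]
Then $r=\varphi-\Phi$ tends to zero in $H^3(I;E_-)$, and $\Delta r=\partial_s^2r-Vr-f$ tends to zero in $H^1(I;L^2_{\rm loc})$. By elliptic regularity, $r\to0$ in $H^1(I;H^2(|z|<R))$, and this space embeds in $L^\infty$.
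\end{proof}

\subsection{Energy growth}

The last estimate uses the conserved quadratic form of a moving soliton, as in \cite{MM1}.

\begin{lem}\label{growth}
Let $S$ be a soliton with parameter $p(t)=(\lambda,y+tv,v)$, $|v|\le\bar v$. If $(\Box-5S^4)d=0$ and $d[0]\in\HH$, then for $t\ge0$
\[
\big\|d[t]-e^{\mu t/(\gamma_v\lambda)}a_{p(0)}(d[0])\,\bY^+_{p(t)}\big\|_\HH\lesssim(1+t/\lambda)\|d[0]\|_\HH .
\]
\end{lem}

\begin{proof}
Take $p=p(0)=(1,0,v)$. In the variable $x-vt$ the equation generates a group $e^{t\mathcal L}$ on $\HH$, and $\mathcal L\bY_p^\pm=\pm(\mu/\gamma_v)\bY_p^\pm$. The group preserves the symmetric form $\mathcal Q(\bg,\bg')=\Omega(\bg,\mathcal L\bg')$. For $\bg=(f,g)$ with $f=\tilde f\circ B_v$,
\[
\mathcal Q(\bg,\bg)=\|g+v\cdot\nabla f\|_{L^2}^2+\gamma_v^{-1}\int|\nabla\tilde f|^2-V\tilde f^2 .
\]
This is a compact perturbation of a positive definite form. By Lemma \ref{spec} it has index one. Its kernel is spanned by $\partial_\lambda\bW_p$ and $\partial_y\bW_p$, which are fixed by the group.

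On the plane spanned by $\bY_p^\pm$, the form has signature $(1,1)$. So it is nonnegative on the invariant complement $\{\Omega(\cdot,\bY_p^\pm)=0\}$, where it is comparable to the squared distance to the kernel. The constants are uniform for $|v|\le\bar v$, by continuity. On this complement the distance to the kernel therefore stays bounded. It controls the increment of the solution over a unit time, so the solution grows at most linearly. Finally, the $\bY_p^-$ component decays, and the $\bY_p^+$ component is the displayed term.
\end{proof}

\end{document}
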